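\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\rb}{\bar\rho}
\newcommand{\sg}{\bar\sigma}
\newcommand{\eb}{\bar\epsilon}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
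\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{On multiplicity one for torsion classes for $\GL_n$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove multiplicity one for ordinary mod $p$ Hecke eigenclasses of minimal level and large Galois image in the cohomology of locally symmetric spaces for $\GL_n$ over a CM field. The rank and the degree of the field are arbitrary, and the classes need not lift to characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

We prove a mod $p$ multiplicity one theorem for the locally symmetric spaces of $\GL_n$ over a CM field $F$. These spaces have no complex structure, and their cohomology at a given maximal ideal of the Hecke algebra may be entirely torsion. Neither $q$-expansions nor multiplicity one for cusp forms on $\GL_n$ is then available. Our proof uses the endoscopic classification for quasi-split unitary groups \cite{Mok}, and inherits its dependence on the twisted weighted fundamental lemma.

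For modular curves, Diamond \cite{Dia} deduced multiplicity one from the Taylor--Wiles method: patching shows that the cohomology is free over the Hecke algebra, and the rank is computed in characteristic $0$. Calegari and Geraghty \cite{CG} extended the freeness statement to $\GL_n$ over number fields, assuming conjectures on Galois representations and on the vanishing of cohomology. Their method determines the rank only when there is a point of characteristic $0$, and leaves the multiplicity of a torsion class open. Since then Galois representations have been attached to torsion classes by Scholze \cite{Sch}, and much has been proved about their local properties \cite{ACC,Hev,AHTW}. These results describe the Hecke algebra, but not the rank of the module on which it acts. We determine that rank in the ordinary case, without assuming the conjectures of \cite{CG}.

Let $F$ be a CM field containing an imaginary quadratic field, with maximal totally real subfield $F^+$ of degree $f$ and complex conjugation $c$. Let $n\geq2$, and let $p>4n-3$ be a prime which splits completely in $F$. Put
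\[d=fn^2,\qquad d^\pm=\frac{fn(n\pm1)}2,\qquad q_0=d^-,\qquad l_0=fn-1=d^+-d^--1.\]
Let $K=\prod_vK_v\subset\GL_n(\A_F^\infty)$, where $K_v$ is the pro-$p$ Iwahori subgroup for $v\mid p$ and a standard parahoric subgroup otherwise. The orbifold
\[Y=\GL_n(F)\backslash\bigl(\GL_n(\A_F^\infty)/K\times\GL_n(F\otimes\R)/\R_{>0}K_\infty\bigr)\]
has dimension $d-1=2q_0+l_0$, and its stabilizers have order prime to $p$.

Let $k$ be a large finite field of characteristic $p$. The Hecke algebra of $Y$ is generated over $W(k)$ by the spherical operators outside a finite set of places, together with the operators $U_{v,i}$ and the diamond operators at $v\mid p$. Let $\m$ be a maximal ideal with residue field $k$ and $H^*(Y,k)_\m\neq0$. Suppose that $\m$ is \emph{ordinary}, that is, contains no $U_{v,i}$. At $v\mid p$ it then defines a character $(\theta_{v,1},\dots,\theta_{v,n})$ of $(\Q_p^\times)^n$, with $U_{v,i}$ corresponding to $\theta_{v,1}\cdots\theta_{v,i}(p)$. We put $\delta_{v,i}=\theta_{v,i}\eb^{\,1-i}$, where $\epsilon$ is the cyclotomic character and uniformizers correspond to geometric Frobenius elements. Let $\rb:G_F\to\GL_n(k)$ be the representation attached to $\m$ in \cite{Sch}, normalized as in \cite{ACC}.

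\begin{thm}\label{thm:main}
Assume the following.
\begin{enumerate}
\item The image of $\rb\times\rb^c$ contains $\SL_n(\F_p)\times\SL_n(\F_p)$, and $\rb$ is decomposed generic.
\item For $v\nmid p$, inertia at $v$ acts unipotently in $\rb$, and trivially if $v$ is not split over $F^+$. The block sizes of $K_v$ form the transpose of the Jordan type of a generator of the image of inertia.
\item For $v\mid p$ and $i<j$, we have $\delta_{v,i}/\delta_{v,j}\neq1,\eb$.
\end{enumerate}
Then the lowest and highest degrees of $H^*(Y,k)_\m$ are $q_0$ and $q_0+l_0$, and
\[\dim_kH^{q_0}(Y,k)[\m]=1.\]
Moreover, $H^{q_0+l_0}(Y,W(k))_\m$ is free of rank one over the quotient of the Hecke algebra which acts faithfully on it.
\end{thm}

Here \emph{decomposed generic} means that there is a rational prime $s\neq p$, split completely in $F$, such that at each $v\mid s$ the representation $\rb$ is unramified and the Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\neq s$ for $i\neq j$.

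\begin{rem}
Condition (2) says that the level is minimal, and is automatic at tame level one. Multiplicity one can fail without local hypotheses, already for modular curves \cite{Kil}. We do not treat non-ordinary $\m$, and (1) excludes the case where $\rb^c$ is a twist of $\rb$ or of its dual.
\end{rem}

As in \cite{Sch}, we place the cohomology of $Y$ in the boundary of a Shimura variety for $U(n,n)$, where it is congruent to cusp forms. Multiplicity one is known for those cusp forms, and our task is to carry it across the congruence. A choice of ordinary refinement moves the top cohomology of $Y$ into the middle degree $d$. This is the degree shifting of \cite[\S5]{ACC}, and it is combined with the vanishing theorem of Caraiani--Scholze and Koshikawa \cite{CS,Kos}. The Galois action on the Shimura variety cuts out a summand of generic rank at most one which still surjects onto our boundary classes. For modular curves, this use of the Galois action on the boundary is in \cite{HP}. These constructions occupy Section~\ref{sec:boundary}.

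A module of generic rank one can have non-cyclic quotients. To exclude this we show that the patched Hecke algebra of $U(n,n)$ is regular at the generic point of the boundary. Its residual representation is reducible, and Taylor--Wiles primes do not control the extensions between the two constituents. We control them by twisting with a character of large $p$-power order, using Mazur and Rubin's method for lowering Selmer ranks \cite{MR}. The passage from Selmer groups to the reducibility ideal follows \cite{BC,BK}. This is done in Section~\ref{sec:red}. In Section~\ref{sec:mult} we patch, and conclude from the fact that a reflexive module of rank one over a regular local ring is free.

\section{The Siegel boundary of the unitary Shimura variety}\label{sec:boundary}

In this section we construct the complexes to be patched, and describe their boundary and their points of characteristic $0$. We assume (1)--(3) throughout.

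\subsection{Twists}\label{ss:twist}
Let $S_0$ consist of $p$, the primes ramified in $F$, and the primes below the level $K$. Choose a prime $t>\max(p,2fn)$ which does not divide $|\GL_n(k)|$. By Kummer theory and Chebotarev's theorem, there are a prime $\ell\notin S_0$, split completely in $F$, and a Dirichlet character $\chi_0$ of conductor $\ell$ and order $t(p-1)$, such that $t$ divides the order of $\chi_0(s)$ for all $s\in S_0$. Enlarge $k$ to contain the values of $\bar\chi_0$ and all eigenvalues of $\rb$. Put
\[\sg=\rb\otimes\bar\chi_0\eb^{\,-n},\qquad\sg'=\sg^{c,\vee}\otimes\eb^{\,1-2n},\qquad\bar r=\sg\oplus\sg'.\]
By (1), the modules $W=\Hom(\sg',\sg)$ and $W'=\Hom(\sg,\sg')$ are absolutely irreducible.

Each decomposition group above $S_0\cup\{\ell\}$ contains an element which acts on $\sg$ by a scalar $\xi$ of order $t$, on $\sg'$ by $\xi^{-1}$, and trivially on $\mu_p$. So all local subquotients of $W$ and $W'$ have $H^0=H^2=0$ at these places. In particular,
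\begin{equation}\label{eq:acyclic}
H^1(F_v,W)=H^1(F_v,W')=0\qquad\text{for $v\nmid p$ above $S_0\cup\{\ell\}$.}
\end{equation}
The field cut out by $\chi_0$ is totally ramified at $\ell$. We may therefore choose the prime $s$ in (1) so that $\chi_0(s)$ has order $t$. Hence $\bar r$ is also decomposed generic.

A \emph{twisting datum} consists of an integer $a\geq1$, a finite set $R$ of places of $F$, and a character $\chi_1$ of $G_F$ of order dividing $p^a$, with the following properties.
\begin{itemize}
\item The places in $R$ are split over $F^+$ and lie over distinct primes outside $S_0\cup\{\ell\}$.
\item The character $\chi_1$ is unramified outside $R$ and trivial at the places above $p$. On inertia at each $\fq\in R$ it has order $p^a$.
\item For $\fq\in R$, each of $\sg(\Frob_\fq)$ and $\sg'(\Frob_\fq)$ has $n$ distinct eigenvalues, and they share exactly one.
\end{itemize}
The trivial datum has $R=\emptyset$ and $\chi_1=1$. Put $\chi=\chi_0\chi_1$ and $\cO=W(k)[\zeta]$, where $\zeta$ has order $p^a$, and let $\varpi=\zeta-1$. Let $S$ be a finite set of rational primes containing $S_0$, $\ell$, the primes below $R$, and the primes omitted from the Hecke algebra of $Y$.

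A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of places of $F$ outside $S$, split over $F^+$ and with no two conjugate. For $v\in Q$ we require that $\mathrm Nv\equiv1\bmod p^N$ and that $\sg(\Frob_v)$ and $\sg'(\Frob_v)$ have no common eigenvalue, and we fix a simple eigenvalue $\alpha_v$ of $\sg(\Frob_v)$. Let $\Delta_Q\cong(\Z/p^N)^{Q}$ be the corresponding quotient of $\prod_{v\in Q}k(v)^\times$.

\subsection{Level and coefficients}
Let $G/F^+$ be the unitary group of the split skew-Hermitian form of rank $2n$ over $F$. Let $P$ be its Siegel parabolic, with Levi factor $\GL_n/F$. Above each split place of $F^+$ choose a place $v$ of $F$, taken in $R\cup Q$ when possible. It identifies the local group with $\GL_{2n}(F_v)$. The first block of the Levi factor is $\GL_n(F_v)$, and the second is $\GL_n(F_{v^c})$, embedded by the inverse transpose about the antidiagonal. We use the following level.
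\begin{itemize}
\item Above $p$: the pro-$p$ Iwahori subgroup.
\item At non-split places: the stabilizer of the standard lattice. It is transitive on $P\backslash G$.
\item Above $\ell$ and at $R$: the Siegel parahoric, with the character given by $\chi\circ\det$ on the Levi factor.
\item At $Q$: the subgroup of the parahoric of type $(1,2n-1)$ on which the first diagonal entry is trivial in $\Delta_Q$.
\item At the other split places: the parahoric whose type is the termwise sum of the partitions of $n$ attached to $K_v$ and $K_{v^c}$.
\end{itemize}
The locally symmetric space $X_Q$ of this level has complex dimension $d$. Adjoining the similitudes $\diag(1_n,u1_n)$, $u\in\widehat\Z^\times$, to the level identifies it with a Shimura variety over $\Q$ for the unitary similitude group. Its stabilizers have order prime to $p$, since $[F(\mu_p):F]>2n$.

Choose a regular dominant weight $\lambda=(\lambda_{v,i})$, indexed by the $f$ chosen places $v\mid p$ and by $1\leq i\leq2n$. We take all entries divisible by $p-1$, and so spread out that distinct subfamilies of the integers $h_{v,i}=\lambda_{v,i}+2n-i$ have distinct sums. Let $\cV$ be the $\cO$-local system defined by $\lambda$ and by the characters at $\ell$ and $R$.

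A \emph{shuffle} is a family $J=(J_v)$ of $n$-element subsets of $\{1,\dots,2n\}$, one for each chosen $v\mid p$. Its length
\[L=L(J)=\#\{(v,i,j):i\in J_v,\ j\notin J_v,\ i<j\}\]
can be any integer in $[0,d]$. Form a list $\delta^J_v$ of $2n$ characters by putting
\[\delta_{v,i}\bar\chi_0\eb^{\,-n}\qquad\text{and}\qquad\delta_{v^c,n+1-i}^{-1}\bar\chi_0^{-1}\eb^{\,1-n}\qquad(i=1,\dots,n)\]
in order into the positions of $J_v$ and of its complement, respectively. These characters are distinct. Together with $\bar r$ they define an ordinary maximal ideal for $G$, with the same conventions as for $\GL_n$. At $v\in Q$ we also localize the positive Hecke algebra of $\GL_1\times\GL_{2n-1}$, at the ideal given by $\alpha_v$ and the remaining eigenvalues of $\bar r(\Frob_v)$. Localizing the cohomology of $X_Q$ and of its Borel--Serre boundary, with coefficients in $\cV$, we obtain an exact triangle
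\[C_{c,Q}\longrightarrow C_Q\longrightarrow C_{\partial,Q}.\]

Only the Siegel stratum contributes to $C_{\partial,Q}$ \cite[Theorem 2.4.2]{ACC}. Its cohomology is computed by parabolic induction from $\GL_n/F$, and carries the Hecke operators of $\GL_n$ outside $S\cup Q$. It decomposes according to the double cosets of $P$ and the level at the places above $S\smallsetminus\{p\}$. Choose at $\ell$ and $R$ the identity coset, and elsewhere the coset which induces the level $K$ on the Levi factor. Let $D_Q$ be the corresponding summand of $C_{\partial,Q}$, localized at the twist of $\m$ by $\bar\chi_0$. We omit $Q$ when it is empty, and write $D^J_Q$ when the shuffle varies.

\begin{prop}\label{prop:boundary}
\leavevmode
\begin{enumerate}
\item These complexes are perfect over $\cO[\Delta_Q]$, and $-\Lot_{\cO[\Delta_Q]}\cO$ takes them to the complexes for $Q=\emptyset$.
\item The cohomology of $C_Q\Lot_\cO k$ lies in degrees $\geq d$, and that of $C_{c,Q}\Lot_\cO k$ in degrees $\leq d$.
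\item $C_{\partial,Q}[1/p]=0$.
\item There is an isomorphism
\[D\Lot_\cO\cO/p\cong R\Gamma(Y,k)_\m\otimes_k\cO/p\,[-L]\]
which twists the Hecke operators of $\GL_n$ by $\chi$. The complex of $k[\Delta_Q]$-modules $(D^J_Q\Lot_\cO k)[L(J)]$ is independent of $J$.
\end{enumerate}
\end{prop}

\begin{proof}
The $p$-group $\Delta_Q$ acts freely, so the complexes are perfect and their derived coinvariants have parahoric level at $Q$. To remove this level, note that the Iwahori--Hecke algebra at $v\in Q$ is $k[\Z^{2n}\rtimes S_{2n}]$ modulo $\varpi$. After localizing its center, a module for it splits into $2n$ summands according to the position of the simple eigenvalue $\alpha_v$, and $S_{2n}$ permutes these summands transitively. So its $S_{2n}$-invariants project isomorphically onto the $S_{2n-1}$-invariants of the first summand. As $p>2n$, this proves (1). The isomorphisms are given by Hecke correspondences at $Q$, so they commute with the Galois action and with the other Hecke operators.

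Part (2) is the vanishing theorem at decomposed generic maximal ideals \cite{CS,Kos}.

The rational cohomology of the Siegel stratum is that of $\GL_n/F$ with the Kostant weights of $\lambda$. It is cuspidal, since $\sg$ and $\sg'$ are irreducible \cite[Theorem 2.4.10]{ACC}. Clozel's purity lemma would then divide the $h_{v,i}$, for each $v$, into two sets of size $n$ which are translates of one another. Since $n\geq2$, this contradicts the choice of $\lambda$. This proves (3).

For (4), Hida's independence of weight replaces $\lambda$ by the trivial weight modulo $p$. We then use the computation of the derived ordinary parts of a parabolic induction \cite[\S5.3]{ACC}. It gives a filtration, functorial in the inducing complex, with one graded piece for each shuffle $J'$. That piece is the ordinary part for the Levi factor shifted by $-L(J')$, with the two lists of characters $\delta$ interleaved according to $J'$ after the first is multiplied by $\eb^{\,-n}$. On $D$, the product of the characters in the first list is determined by the central character, and equals $\det\sg|_{G_{F_v}}$. Compare the parts of order $t$: no $n$ members of $\delta^J_v$ have this product except those indexed by $J_v$. So only $J'=J$ survives. Twisting by the global character $\chi\circ\det$ identifies the inducing complex with that of $Y$. At level $Q$ the same argument applies, and the inducing complex does not involve $J$.
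\end{proof}

By (2), $H^d(C_Q)$ is $\cO$-free and surjects onto $H^d(D_Q)$. Let $\T_Q$ be the $\cO[\Delta_Q]$-algebra of endomorphisms of $H^d(C_Q)$ generated by the spherical operators at split places outside $S\cup Q$.

\begin{prop}\label{prop:classical}
The ring $\T_Q$ is reduced. Each $\overline\Q_p$-point of it gives a representation $r\cong r^{c,\vee}\epsilon^{1-2n}$ of $G_F$ with semisimplified reduction $\bar r$ and the following local properties.
\begin{enumerate}
\item At a chosen place $v\mid p$, it is upper triangular. Its diagonal characters lift $\delta^J_v$, and their restrictions to inertia do not depend on the point.
\item Above $\ell$ and at $R$, it is the sum of two unramified representations of rank $n$, twisted by $\chi$ and $(\chi^c)^{-1}$ respectively.
\item At $v\in Q$, it is the sum of an unramified representation and a character lifting $\alpha_v$. On inertia, this character gives the action of $\Delta_Q$.
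\item At the places not conjugate to any of the above, inertia acts unipotently, with the same Jordan type as in $\bar r$.
\end{enumerate}
Each Hecke eigenspace in $H^d(C)\otimes\overline\Q_p$ has distinct Hodge--Tate weights as a representation of $G_{\Q_p}$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:boundary}(3) the rational cohomology is interior, so it comes from discrete automorphic representations $\pi$, and $\T_Q$ is reduced. Every summand of the Arthur parameter of $\pi$ is conjugate self-dual. Conjugate duality exchanges $\sg$ and $\sg'$, which are irreducible and are not twists of each other. So the parameter is a single cuspidal representation of $\GL_{2n}(\A_F)$. It is tempered, and its Galois representation $r$ satisfies local-global compatibility \cite{Car}.

We go through the places, and check at the same time that outside $Q$ each local packet contributes at most one line.

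At $p$, the ordinary subspace is a line and (1) holds; see \cite{Ger} and \cite[Theorem 2.4]{Tho}. At $\ell$ and $R$, the vectors of the given type are computed in the Jacquet module for $P$. The two blocks have different inertial characters, so $\pi_v$ is irreducibly induced from twists of two generic spherical representations. This gives (2) and one line. The same argument gives (3), because $\alpha_v$ is simple and $\mathrm Nv\equiv1\bmod p$.

At the other places above $S_0$, \eqref{eq:acyclic} shows that $r$ is locally the direct sum of a lift of $\sg$ and a lift of $\sg'$. If the place is not split, conjugate duality exchanges these summands, and they have no common constituent. The packet is then a single representation induced from $P$. It has at most one line of fixed vectors, and has one only if $r$ is unramified. If the place is split, let $\mathbf a$ be the Jordan type of inertia in $\bar r$, so that the level has type $\mathbf a^t$. The Jordan type $\mathbf b$ in $r$ dominates $\mathbf a$. The representation $\pi_v$ is induced from Steinberg representations of sizes $\mathbf b$. By Mackey's formula, its fixed vectors are counted by the matrices of zeros and ones with row sums $\mathbf b$ and column sums $\mathbf a^t$. There are none unless $\mathbf a$ dominates $\mathbf b$, and there is exactly one if $\mathbf b=\mathbf a$. The remaining places are hyperspecial, so (4) follows.

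Now take $Q=\emptyset$. By \cite{Mok}, $\pi$ has multiplicity one. So each discrete series representation at infinity contributes at most one line to a Hecke eigenspace. These representations are indexed by shuffles $J'$. By the de Rham comparison theorem and the dual BGG decomposition \cite{LLZ}, the corresponding Hodge--Tate weights are the sums $\sum_v\sum_{i\in J'_v}h_{v,i}$, up to a common sign and shift. They are distinct.
\end{proof}

The eigenspaces have dimension up to $\binom{2n}{n}^f$. The next lemma removes this archimedean multiplicity.

\begin{lem}\label{lem:idem}
There are a procyclic pro-$t$ subgroup $\Gamma\subset G_\Q$ and a character of $\Gamma$ whose projector $e$ has the following properties. It acts as the identity on $H^*(D_Q\Lot_{\cO[\Delta_Q]}A)$, for all $Q$ and all finite quotients $A$ of $\cO[\Delta_Q]$. It has rank at most one on each Hecke eigenspace in $H^d(C)\otimes\overline\Q_p$.
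\end{lem}

\begin{proof}
Let $E$ be the Galois closure of $F$, so that $G_{\Q_p}\subset G_E$, and let $\Phi$ be a CM type. Consider an eigensystem with Galois representation $r$ and central character $\psi$ on the similitude group. At almost all primes split in $E$, its Hecke polynomial for the Hodge cocharacter is the characteristic polynomial of Frobenius on
\[V(r,\psi)=\eta_\psi\otimes\bigotimes_{\tau\in\Phi}\wedge^nr^\tau,\]
where $\eta_\psi$ is a character of $G_E$ determined by $\psi$. The weight, the level and $r$ determine $\psi$ up to a quadratic character.

Choose $g\in G_{\Q_p}$ generating a pro-$t$ group $\Gamma$, with $\xi=\chi_0(g)$ of order $t$. The eigenvalues of $g$ on $V(r,\psi)$ are $\eta_\psi(g)\xi^{2j-fn}$ for $0\leq j\leq fn$. They are roots of unity of order prime to $p$, and are the same for all eigensystems in our localization. The two extreme ones are simple. Residually they belong to the lines $\bigotimes\det\sg^\tau$ and $\bigotimes\det\sg'^{\tau}$.

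The Siegel stratum lies over the zero-dimensional strata of the minimal compactification. By Pink's theorem \cite[Theorem 4.2.1]{Pink}, Galois acts on its cohomology through the reciprocity law of those strata. That law is given by a conjugate of the Hodge cocharacter which is central in the Levi factor, and such a cocharacter is the weight of one of the two extreme lines. So $g$ acts on the cohomology of $D_Q\Lot A$ by one fixed extreme eigenvalue; Tate twists and the coefficients at $p$ and $Q$ do not affect it, as $t\nmid p(p-1)$. Let $e$ be the projector for this eigenvalue.

Let $V$ be a Hecke eigenspace. By the congruence relation \cite{Wed,DHKZ}, Frobenius on $V$ satisfies the Hecke polynomial. By Chebotarev's theorem, the eigenvalues on $V$ of any element of $G_E$ are among its eigenvalues on the finitely many $V(r,\psi)$. These are triangular on $G_{\Q_p}$, so the semisimplification of $V|_{G_{\Q_p}}$ is a sum of characters $\alpha$. At each element, $\alpha$ agrees with one of the diagonal characters $\beta$ of the $V(r,\psi)$. Take an open subgroup $H$ on which every $\alpha/\beta$ is trivial or has infinite image. A coset of $H$ is not a finite union of sets of measure zero, so $\alpha$ agrees with a single $\beta$ on $gH$, and hence at $g$ and on $H$. If $\alpha(g)$ is our extreme eigenvalue, then $\beta$ is the corresponding extreme character. This determines the Hodge--Tate weight of $\alpha$. By Proposition~\ref{prop:classical}, there is at most one such $\alpha$, counted with multiplicity.
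\end{proof}

\section{The reducibility ideal}\label{sec:red}

In this section we bound the reducible locus of $\T=\T_Q$ and the number of equations which define it. Assume that $\T\neq0$, and let $\m_\T$ be its maximal ideal.

By \cite[\S\S1.4--1.5]{BC}, the representations of Proposition~\ref{prop:classical} assemble into
\[r=\begin{pmatrix}A&B\\B'&A'\end{pmatrix},\qquad\T[r(G_F)]=\begin{pmatrix}M_n(\T)&M_n(\fb)\\M_n(\fb')&M_n(\T)\end{pmatrix},\]
where $\fb$ and $\fb'$ are finitely generated $\T$-submodules of $\T[1/p]$. The ideal $I=\fb\fb'\subset\m_\T$ is the smallest ideal modulo which $\tr r$ is the sum of the traces of lifts of $\sg$ and $\sg'$. These lifts are unique up to isomorphism. They are $\sigma=A\bmod I$ and $\sigma'=A'\bmod I\cong\sigma^{c,\vee}\epsilon^{1-2n}$. The entries of $B$ and $B'$ give injections
\begin{equation}\label{eq:ext}
\Hom_\T(\fb,k)\hookrightarrow H^1(F,W),\qquad\Hom_\T(\fb',k)\hookrightarrow H^1(F,W').
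\end{equation}
Fix an element $z$ of inertia above $\ell$ with $\xi=\chi_0(z)$ of order $t$. By Proposition~\ref{prop:classical}(2), we may assume that $r(z)=\diag(\xi1_n,\xi^{-1}1_n)$.

The local properties of the points pass to $\T$, because $\T$ is reduced and flat over $\cO$. At $v\nmid p$ above $S_0\cup\{\ell\}$, and at $Q$, the local cohomology of $W$ and $W'$ vanishes. By successive approximation, $r|_{G_{F_v}}$ is conjugate there to a block diagonal representation, by a unit of $\T[r(G_F)]$. At $v\mid p$, the $2n$ distinct residual characters give orthogonal idempotents $e_i\in\T[r(G_{F_v})]$. We have $e_ir(G_{F_v})e_j=0$ for $i>j$, since this holds at every point. So $r|_{G_{F_v}}$ can be conjugated to be triangular in the order given by $J$.

In particular, take the trivial twisting datum and a shuffle of length $d-i$, where $i$ is the highest degree of $H^*(Y,k)_\m$. Then $H^d(D)\neq0$, so $\T\neq0$. It follows that $\rb|_{G_{F_v}}$ has a unique flag with graded pieces $\delta_{v,1},\dots,\delta_{v,n}$, for every $v\mid p$.

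\begin{lem}\label{lem:kills}
Let $A_0$ be a finite quotient of $\cO[\Delta_Q]$, and let $\cE\subset H^d(D_Q\Lot A_0)$ be stable under the Hecke operators of $\GL_n$. Suppose that the Hecke algebra of $G$ acts on $\cE$ through $\T$. Then $I\cE=0$. For $\tau$ in inertia at $\fq\in R$, the element $\det\sigma(\tau)$ acts on $\cE$ by $\chi_1(\tau)^n$.
\end{lem}

\begin{proof}
For almost all split $v$, the characteristic polynomial of $r(\Frob_v)$ acts on $\cE$ as a product $P_vP'_v$ of two Hecke polynomials for $\GL_n$, which lift those of $\sg$ and $\sg'$. Up to a power of $\mathrm Nv$, the element $(-1)^nP_v(0)$ is the central Hecke operator at $v$. The center acts through the idele class group, so $(-1)^nP_v(0)=\omega(\Frob_v)$ for a continuous character $\omega:G_F\to\mathrm{Aut}(\cE)$. On inertia at $R$ it equals $\chi_1^n$.

Let $u\in\ker\bar r$ and $j\in\{1,2\}$. The characteristic polynomial of $r(z^ju)$ has a unique monic factor lifting $(X-\xi^j)^n$. Let $d_j(u)\in\T$ be the product of its roots. By Chebotarev's theorem, $\xi^{-jn}d_j(u)$ acts on $\cE$ as $\omega(u)$, for both values of $j$. The invariant submodule belonging to this factor is the graph of a matrix congruent to $B'(u)/(\xi^{2j}-1)$ modulo $\m_\T\fb'$. Hence
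\[\xi^{-jn}d_j(u)\equiv\det A(u)+\frac{\tr B(u)B'(u)}{\xi^{2j}-1}\pmod{\m_\T I}.\]
Comparing $j=1$ and $j=2$, we find that $\tr B(u)B'(u)$ lies in $I_1=\Ann\cE+\m_\T I$.

Modulo $\m_\T\fb$ and $\m_\T\fb'$, the maps $B$ and $B'$ are additive on $\ker\bar r$. So $\tr B(u)B'(u')+\tr B(u')B'(u)\in I_1$. Conjugating $u$ by $z$ multiplies the two terms by $\xi^2$ and $\xi^{-2}$, so each of them lies in $I_1$. Since $\bar r(z)$ is central and acts on $W$ by a nontrivial scalar, restriction to $\ker\bar r$ is injective on $H^1(F,W)$. By \eqref{eq:ext} and the irreducibility of $W$, the $B(u)$ therefore span $M_n(\fb/\m_\T\fb)$. The same holds for $B'$. Thus $I\subset I_1$, and $I\cE=0$ by Nakayama's lemma. Uniqueness of the factorization now shows that $\det\sigma$ and $\omega$ agree on $\ker\bar r$, which contains inertia at $R$.
\end{proof}

For $\fq\in R$, fix $\tau_\fq$ in inertia with $\chi_1(\tau_\fq)=\zeta$. The matrix $r(\tau_\fq)$ commutes with $r(G_{F_\fq})$ and satisfies $(X-\zeta)(X-1)$. So $\sigma$ and $\sigma'$ are locally sums of characters. Let $x_{\fq,i}$ and $x'_{\fq,i}$ be their values at $\tau_\fq$; each is a root of $(X-\zeta)(X-1)$ in $\T/I$. Let $\fj\supset I$ be the ideal generated modulo $I$ by all $x_{\fq,i}-\zeta$ and $x'_{\fq,i}-1$.

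\begin{lem}\label{lem:TW}
There are an integer $\nu\geq l_0$ and Taylor--Wiles sets $Q_N$ of level $N$ and size $\nu$ such that, for all $N$ and all shuffles, $\T_{Q_N}/\fj$ is a quotient of $\cO[[X_1,\dots,X_{\nu-l_0}]]$.
\end{lem}

\begin{proof}
The traces of $\sigma$ generate $\T/I$. So the tangent space of $\T/(\fj,\varpi)$ embeds in a Selmer group for $\ad\rb$ over $F$, with the following local conditions.
\begin{itemize}
\item At $v\mid p$: triangular deformations with unramified diagonal. By (3), the strictly triangular matrices have $H^0=H^2=0$. So this space has dimension $h^0(F_v,\ad\rb)+n(n-1)/2$.
\item At $v\in Q$: deformations ramified only on the $\alpha_v$-eigenline. This space has dimension $h^0+1$.
\item Elsewhere: deformations which preserve the Jordan type of inertia, after untwisting by $\chi$. This space has dimension $h^0$ \cite[\S2.4.4]{CHT}.
\end{itemize}
By the Greenberg--Wiles formula, the dimension of the Selmer group exceeds that of the dual Selmer group by $1+fn(n-1)-fn^2+|Q|=|Q|-l_0$.

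Let $\nu$ be the dimension of the dual Selmer group for $Q=\emptyset$. It suffices to find, for each nonzero class $\kappa$ in it, a Taylor--Wiles place at which $\kappa(\Frob_v)$ has nonzero entry in position $(\alpha_v,\alpha_v)$. As $p\geq2n+2$, the group $\rb(G_{F(\mu_p)})$ has $H^1(-,\ad\rb)=0$ \cite{GHTT}. As also $\eb\neq1$, the class $\kappa$ stays nonzero over the field cut out by $\rb$ and $\mu_{p^N}$. Its values there span a module containing the scalars or the matrices of trace zero. Take $\gamma\in G_{F(\mu_{p^N})}$ such that $\rb(\gamma)$ has distinct eigenvalues, and let $\alpha$ be one of them. After multiplying $\gamma$ by an element trivial on that field, the $(\alpha,\alpha)$-entry of $\kappa(\gamma)$ is nonzero. The class $\kappa$ is unramified above $\ell$. So we may further multiply $\gamma$ by a power of $z$ to separate the eigenvalues of $\sg$ and $\sg'$. Chebotarev's theorem gives $v$.
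\end{proof}

We now turn to $\fb$ and $\fb'$. Define $\Sel_R(W)\subset H^1(F,W)$ by the following conditions. At $v\mid p$, take the $H^1$ of the submodule of maps which respect the flag of $\bar r$ given by $J$. At $\fq\in R\cup R^c$, Frobenius has the eigenvalue $1$ on $W$ exactly once, so $H^1(F_\fq,W)\cong\Hom(G_{F_\fq},k)$ is a plane. Choose a Frobenius lift $\varphi_\fq$ with $\chi_1\chi_1^c(\varphi_\fq)=1$, compatibly with $c$, and take the line of classes vanishing on $\varphi_\fq$. It is complementary to the unramified line. Elsewhere take the unramified classes. Define $\Sel_R(W')$ in the same way. The classes in \eqref{eq:ext} satisfy all these conditions except possibly those at $R\cup R^c$.

\begin{lem}\label{lem:selmer}
Fix a shuffle of length $L\leq d^-+1$. There is a constant $s_0$ such that for every $a$ there is a twisting datum with $|R|\leq s_0$ and
\begin{itemize}
\item $\Sel_R(W)=0$, if $L\leq d^-$;
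\item $\dim\Sel_R(W)=1$ and $\dim\Sel_R(W')=l_0$, if $L=d^-+1$.
\end{itemize}
\end{lem}

\begin{proof}
The module $W\cong\sg\otimes\sg^c\otimes\eb^{\,2n-1}$ has two extensions $W_\pm$ to $G_{F^+}$. On $W_\pm$, every complex conjugation has invariants of dimension $n(n\pm1)/2$. The same holds for $W'$. The local conditions are stable under $c$, so $\Sel_R(W)=\Sel_R(W_+)\oplus\Sel_R(W_-)$, and likewise for $W'$. By the Greenberg--Wiles formula, the index $\dim\Sel_R-\dim\Sel_R^*$, where $\Sel_R^*$ is the dual Selmer group, equals
\[L-d^\pm\ \text{ for }W_\pm,\qquad d^\mp-L\ \text{ for }W'_\pm.\]
Consider the two modules $W_\pm$ if $L\leq d^-$, and all four modules otherwise. At most one of them has index zero. It suffices to make the \emph{excess} $\min(\dim\Sel_R,\dim\Sel_R^*)$ vanish for each.

Add one place $\fq$ to $R$. This replaces the unramified line by a complement, and changes each dimension by at most one. Suppose that a class in $\Sel^*_R$ is nonzero at $\fq$. By global reciprocity, a class which satisfies the old conditions away from $\fq$ is unramified at $\fq$. So the new Selmer group is the kernel of localization at $\fq$ on the old one. The same holds with the two groups exchanged. Hence the excess does not increase if one of the two groups has nonzero localization, and it decreases if both do.

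We first lower the excesses of the modules of nonzero index, and then that of the remaining module, if there is one. A module of nonzero index always has a nonzero Selmer or dual Selmer class. So at each step it is enough to make at most five given nonzero classes nonzero at $\fq$. The number of steps is bounded in terms of the Selmer groups for $R=\emptyset$, independently of $a$.

It remains to find $\fq$. Let $\Sigma$ be a finite set of places of $F$, none above $\ell$, which generates the class group and contains $R\cup R^c$ and the places above $p$. Let $F_1/F$ be generated by $\mu_{p^a}$, the $p^a$-th roots of the $\Sigma$-units, and the fields cut out by the current characters $\chi_1$ and $\chi_1^c$. This extension is solvable and unramified above $\ell$. Let $b$ generate $\F_p^\times$. Using (1), the perfectness of $\SL_n(\F_p)$, and an element of inertia above $\ell$ on which $\bar\chi_0=b^{n-1}$, we find $\gamma\in G_{F_1}$ with
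\[\sg(\gamma)\sim\diag(1,b^2,\dots,b^{2n-2}),\qquad\sg'(\gamma)\sim\diag(1,b^{-2},\dots,b^{2-2n}).\]
As $p-1>4n-4$, the only repeated eigenvalue is $1$.

Let $F_2/F_1$ be cut out by $\rb$, $\rb^c$ and $\chi_0$. The element $z$ is central in $\Gal(F_2/F)$, so each given class $\kappa$ is nonzero on $G_{F_2}$. By irreducibility, $u\mapsto\kappa(u\gamma)$ is a nonconstant affine map from $G_{F_2}$ to the line of $\gamma$-coinvariants. Its zero set has measure at most $1/p$. Since $p>5$, some $u$ avoids all the zero sets. Choose $\fq$ of degree one with Frobenius close to $u\gamma$.

The $\Sigma$-units are $p^a$-th powers modulo $\fq$. So there is a character of order $p^a$ which is totally ramified at $\fq$, unramified elsewhere, and trivial at $\Sigma$. Multiply $\chi_1$ by it. The conditions at the earlier places do not change.
\end{proof}

\begin{prop}\label{prop:generators}
Let $i$ be the highest degree of $H^*(Y,k)_\m$, and suppose that $L=d-i\leq d^-+1$. Fix a shuffle of length $L$. There is a twisting datum such that, for every $Q$, some $h\in\T_Q$ satisfies $hH^d(D)\neq0$ and
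\begin{itemize}
\item $hI=0$, if $L\leq d^-$;
\item $hI$ lies in an ideal generated by $l_0$ elements of $I$, if $L=d^-+1$.
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:selmer} with $a$ so large that $\varpi^{4s_0}\neq0$ in $\cO/p$. By Proposition~\ref{prop:boundary}(4), $H^d(D)$ has a quotient isomorphic to $\cO/p$ on which $\T$ acts by the homomorphism $y:\T\to\cO/p$ belonging to
\[\sg\chi_1\oplus\sg'(\chi_1^c)^{-1}.\]
In particular $y(I)=0$, and these two summands are the specializations of $\sigma$ and $\sigma'$.

Let $\fq\in R\cup R^c$. Cut $r|_{G_{F_\fq}}$ by the idempotent of $r(\varphi_\fq)$ for the repeated residual eigenvalue. After conjugation, $\varphi_\fq$ and a generator of inertia give two commuting matrices
\[\begin{pmatrix}a_1&b_\fq\\ *&d_1\end{pmatrix},\ \begin{pmatrix}a_2&b_2\\ *&d_2\end{pmatrix}\in\begin{pmatrix}\T&\fb\\\fb'&\T\end{pmatrix}.\]
So $(a_2-d_2)b_\fq=(a_1-d_1)b_2$. We have $y(a_1-d_1)=0$ by the choice of $\varphi_\fq$, while $y(a_2-d_2)$ is $\varpi$ times a unit. Therefore
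\begin{equation}\label{eq:relation}
\varpi b_\fq\in(\ker y)\,\fb.
\end{equation}

Under \eqref{eq:ext}, a functional which kills all the $b_\fq$ gives a class in $\Sel_R(W)$. So $\fb$ is generated by the $b_\fq$ and a submodule $\fb_0$ with at most $\dim\Sel_R(W)$ generators. By \eqref{eq:relation} and the Cayley--Hamilton theorem, $\fb/\fb_0$ is killed by an element $h_1$ with $y(h_1)=\varpi^{2|R|}$. If $L\leq d^-$, then $\fb_0=0$ and we take $h=h_1$. Otherwise construct $\fb'_0$ and $h'_1$ in the same way, and take $h=h_1h'_1$. Then $hI\subset\fb_0\fb'_0$, which has $l_0$ generators. In both cases $y(h)\neq0$.
\end{proof}

\section{Multiplicity one}\label{sec:mult}

Fix a twisting datum and sets $Q_N$ as in Lemma~\ref{lem:TW}. Let $\Lambda=\cO[[\Z_p^\nu]]$, which surjects onto each $\cO[\Delta_{Q_N}]$. We patch along a nonprincipal ultrafilter, as in \cite{Sch2}, using the same sets and the same ultrafilter for all shuffles.

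By Proposition~\ref{prop:boundary}(1), minimal models of our complexes have ranks independent of $N$. We obtain perfect complexes of $\Lambda$-modules $C_{c,\infty}$, $C_\infty$, $C_{\partial,\infty}$ and $D_\infty$, whose cohomology modulo $\m_\Lambda^j$ is the ultraproduct of that at level $Q_N$. Modulo the augmentation ideal they become $C_c$, $C$, $C_\partial$ and $D$. The idempotent $e$ and the product over $N$ of the abstract Hecke algebras act on their cohomology, compatibly with the long exact sequence.

The rings $\T_{Q_N}$ have bounded embedding dimension, by Lemma~\ref{lem:TW} and \eqref{eq:ext}. They patch to a complete Noetherian local $\Lambda$-algebra $\T_\infty$ (or to zero), which is a quotient of $\prod_N\T_{Q_N}$. We keep the notation $I\subset\fj$ for the patched ideals. The ring $\T_\infty/\fj$ is a quotient of $Z=\cO[[X_1,\dots,X_{\nu-l_0}]]$, and $\fj$ is nilpotent modulo $(I,\varpi)$. Hence
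\begin{equation}\label{eq:dim}
\dim\T_\infty/(I,\varpi)\leq\nu-l_0.
\end{equation}
Put $\cM=H^d(C_\infty)$ and $\cN=H^d(D_\infty)$.

\begin{prop}\label{prop:patched}
\leavevmode
\begin{enumerate}
\item $\cM$ is a reflexive $\Lambda$-module on which the Hecke operators act through $\T_\infty$. The summand $e\cM$ surjects onto $\cN$, and $I\cN=0$.
\item The support of $H^*(D_\infty)$ has codimension at least $l_0$ in $\Lambda$.
\item If $\mathfrak P\subset\T_\infty$ is a minimal prime of the support of $\cM$, the fiber of $e\cM$ at $\mathfrak P$ has dimension at most one.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:boundary}(2), $C_\infty$ is a complex of free modules in degrees $\geq d$, and $C_{c,\infty}$ is one in degrees $\leq d$. So $\cM$ is the kernel of a map of free modules, hence reflexive, and it surjects onto $\cN$. By Lemma~\ref{lem:idem}, so does $e\cM$.

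Let $\cM_!$ be the image of $H^d(C_{c,\infty})$ in $\cM$. Top cohomology commutes with base change. So, modulo $\m_\Lambda^j$, this map factors through the ultraproduct of the $\T_{Q_N}$-modules $\mathrm{Im}(H^d(C_{c,Q_N})\to H^d(C_{Q_N}))/\m_\Lambda^j$, which have bounded length. The Hecke action on $\cM_!$ therefore factors through $\T_\infty$. By Proposition~\ref{prop:boundary}(3), $C_{\partial,\infty}$ is acyclic at the augmentation ideal, so $\cM/\cM_!$ is a torsion $\Lambda$-module. As $\cM$ is torsion-free, the action on $\cM$ factors through $\T_\infty$ too. Now apply Lemma~\ref{lem:kills} to the image of $\cN$ in $H^d(D_{Q_N}\Lot\Lambda/\m_\Lambda^j)$; its hypotheses hold for a set of $N$ in the ultrafilter. This gives $I\cN=0$ and proves (1).

By Proposition~\ref{prop:boundary}(4), the complex $\bar D=(D^J_\infty\Lot_\cO k)[L(J)]$ is independent of $J$. Its cohomology lies in degrees $[0,d-1]$. Let $\mathfrak p$ be a prime in its support, and let $i$ be the highest degree of $H^*(\bar D)_{\mathfrak p}$. Choose $J$ of length $d-i$. Then $\mathfrak p$ is in the support of $H^d(D_\infty^J)/\varpi$, which has dimension at most $\nu-l_0$ by (1) and \eqref{eq:dim}. This proves (2).

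For (3), the domain $\T_\infty/\mathfrak P$ is finite over $\Lambda$ and contains it. So there is a prime $\mathfrak x\supset\mathfrak P$ above the augmentation ideal. The fiber of $e\cM_!$ at $\mathfrak x$ is a quotient of one Hecke eigenspace in $eH^d(C_c)[1/p]=eH^d(C)[1/p]$. It has dimension at most one by Lemma~\ref{lem:idem}. By semicontinuity the same is true at $\mathfrak P$, where $\cM_!$ and $\cM$ agree.
\end{proof}

We will use Poincar\'e duality on $Y$. Since $\rb$ is irreducible, cohomology at $\m$ agrees with compactly supported cohomology \cite[Theorem 4.2]{NT}. The adjoints of the $U_{v,i}$ define the ordinary part for the opposite Borel subgroup, and the longest Weyl element carries this to the usual ordinary part. So $H^i(Y,k)_\m$ is dual to $H^{d-1-i}(Y,k)_{\m^\vee}$ for an ordinary ideal $\m^\vee$. Its representation is $\rb^\vee\eb^{\,1-n}$ and its characters are $\delta_{v,n+1-i}^{-1}\eb^{\,1-n}$. It again satisfies (1)--(3).

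\begin{prop}\label{prop:range}
The lowest and highest degrees of $H^*(Y,k)_\m$ are $q_0$ and $q_0+l_0$.
\end{prop}

\begin{proof}
Let $i$ be the highest degree, and suppose that $i>q_0+l_0=d^+-1$. Then $L=d-i\leq d^-$. Take the twisting datum of Proposition~\ref{prop:generators}. Patching gives $h\in\T_\infty$ with $hI=0$ and $h\cN\neq0$. The associated primes of $\cM$ have dimension $\nu+1$, so by \eqref{eq:dim} none of them contains $I$. Hence $h\cM=0$, which is a contradiction. By duality, the cohomology lies in degrees $[q_0,q_0+l_0]$.

We now use \cite[Lemma 6.2]{CG}. It says that a non-acyclic complex of finite free $\Lambda$-modules in degrees $[j-l,j]$ has support of codimension at most $l$. In case of equality, the complex resolves its top cohomology, which is Cohen--Macaulay. Applied to $D_\infty$, together with Proposition~\ref{prop:patched}(2), this shows that both ends of the range are attained.
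\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a shuffle of length $d^-+1=d-(q_0+l_0)$ and the twisting datum of Proposition~\ref{prop:generators}. Then $D_\infty$ is a complex of free modules in degrees $[d-l_0,d]$. By the lemma just quoted, $\cN$ is nonzero and Cohen--Macaulay of dimension $\nu+1-l_0=\dim Z$.

We first show that $\cN$ is free over $Z$. By Lemma~\ref{lem:kills} and the equality $\det r(\tau_\fq)=\zeta^n$, on $\cN$ we have
\[\prod_ix_{\fq,i}=\zeta^n,\qquad\prod_ix'_{\fq,i}=1\qquad(\fq\in R),\]
and every factor is a root of $(X-\zeta)(X-1)$. These equations define a finite local $\cO$-algebra. As $p>n$, its generic fiber is the single reduced point $x_{\fq,i}=\zeta$, $x'_{\fq,i}=1$. So $\fj$ acts nilpotently on $\cN$, and $\fj\cN$ is killed by a power of $p$. Comparing dimensions, we get $Z\cong\T_\infty/\fj$. Thus $\fj$ is a prime not containing $p$, and it is the only associated prime of $\cN$. It follows that $\fj\cN=0$. By the Auslander--Buchsbaum formula, $\cN$ is free over $Z$. Let $\mu\geq1$ be its rank.

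Next we show that the localization $\T_{\infty,\fj}$ is regular. The elements $x_{\fq,i}-1$ and $x'_{\fq,i}-\zeta$ are units at $\fj$, so $I$ generates the maximal ideal of $\T_{\infty,\fj}$. The patched element $h$ of Proposition~\ref{prop:generators} does not kill $\cN$, so it does not lie in $\fj$. Hence this maximal ideal is generated by $l_0$ elements. On the other hand, $\fj$ is in the support of $\cM$, so it contains a prime $\mathfrak P$ of dimension $\nu+1$. Therefore $\T_{\infty,\fj}$ has dimension at least $l_0$, and it is regular of dimension $l_0$.

The module $e\cM$ is reflexive over $\Lambda$, so it is torsion-free and satisfies Serre's condition $S_2$. The ring $\T_\infty/\Ann\cM$ is finite over the normal ring $\Lambda$, and its minimal primes lie over zero. So $(e\cM)_\fj$ is torsion-free and $S_2$, hence reflexive, over $\T_{\infty,\fj}$. By Proposition~\ref{prop:patched}(3) it has rank at most one. A regular local ring is factorial, so $(e\cM)_\fj$ is free of rank at most one. It surjects onto $\cN_\fj$, a vector space of dimension $\mu$ over the residue field. Hence $\mu=1$.

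So $\cN$ is a cyclic Hecke module. By Proposition~\ref{prop:boundary}(4), so is its quotient $H^{q_0+l_0}(Y,k)_\m$. Since $q_0+l_0$ is the highest degree, Nakayama's lemma shows that $H^{q_0+l_0}(Y,W(k))_\m$ is cyclic. This is the last assertion of the theorem. Applying the result to $\m^\vee$ and dualizing gives $\dim_kH^{q_0}(Y,k)[\m]=1$.
\end{proof}

\end{document}
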